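\documentclass[a4paper]{amsart}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}
\usepackage{amssymb}

\newtheorem*{thma}{Main Theorem}
\newtheorem*{ucor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\non}{non}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\sd{\mathbin{\triangle}}
\newcommand\meet{\textsf{\textup{meet}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\zfc{\textsf{\textup{ZFC}}}
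\renewcommand\mid{\mathrel{|}\allowbreak}

\title[Souslin trees at successor cardinals]{Souslin trees at successor cardinals, without the continuum hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct coherent Souslin trees from square principles, with no use of diamond and no instance of $\gch$.
It follows that if $0^\sharp$ does not exist, then the successor of every singular cardinal carries a Souslin tree,
and that the Souslin hypothesis at any regular cardinal above $\aleph_2$ has large cardinal strength.
The same is true at $\aleph_2$, provided that $2^{\aleph_0}\le\aleph_2$.
\end{abstract}

\maketitle
\section*{Introduction}

By the work of Jensen \cite{Jensen} and Shelah \cite{Diamonds}, for every uncountable cardinal $\lambda$,
the conjunction of $\square_\lambda$ and $2^\lambda=\lambda^+$ yields a $\lambda^+$-Souslin tree.
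Gregory \cite{Gregory} and Rinot \cite{Rinot17,Rinot19} obtained such trees from far weaker forms of incompactness, while keeping the hypothesis $2^\lambda=\lambda^+$.
Lambie-Hanson and Rinot \cite{LHR} showed that if $\lambda=\theta^+$ for an uncountable $\theta$, then $2^\theta=\theta^+$ may be assumed instead.
These theorems show that the absence of higher Souslin trees requires large cardinals, but only in the presence of an instance of $\gch$.
They leave room for the possibility that, as happens at $\aleph_1$ \cite{ST}, one could dispose of the trees by enlarging the power sets of small cardinals.
In this paper, we rule this out everywhere above $\aleph_2$.

\begin{thma}
Suppose that $\lambda$ is an uncountable cardinal for which $\square_\lambda$ holds.
Each of the following implies that there exists a uniformly coherent $\lambda^+$-Souslin tree:
\begin{enumerate}
\item $\lambda$ is singular, $\cf([\lambda]^{\le\theta},{\s})\le\lambda^+$ for every uncountable $\theta<\lambda$,
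and $\square(\mu)$ holds for cofinally many successor cardinals $\mu<\lambda$;
\item $\lambda\ge\aleph_2$ is a successor cardinal, and $\square(\lambda)$ holds;
\item $\lambda=\aleph_1$, and either $\non(\mathcal M)\le\aleph_2$ or $\mathfrak b_{\aleph_1}=\aleph_2$.
\end{enumerate}
\end{thma}

The hypotheses of Clauses (1) and (2) place no bound on the continuum function, and inner model theory supplies them:

\begin{ucor}
\begin{enumerate}
\item If there are no $\lambda^+$-Souslin trees for some singular cardinal $\lambda$, then $0^\sharp$ exists.
\item If there are no $\lambda^+$-Souslin trees for some successor cardinal $\lambda\ge\aleph_2$,
then either $\lambda$ is weakly compact in $\mathrm L$ or $\lambda^+$ is Mahlo in $\mathrm L$.
\item If $2^{\aleph_0}\le\aleph_2$ and there are no $\aleph_2$-Souslin trees, then $\aleph_2$ is Mahlo in $\mathrm L$.
\end{enumerate}
In particular, if $\mathrm L$ has no inaccessible cardinals, then there is a $\kappa$-Souslin tree for every regular $\kappa\ge\aleph_3$.
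\end{ucor}

For a strong limit $\lambda$, the first clause is a classical consequence of the covering lemma.
The point is that it now applies to every singular cardinal, for instance to $\aleph_\omega$ when $2^{\aleph_0}>\aleph_\omega$.
The Main Theorem does not cover a weakly inaccessible $\lambda$, nor $\lambda=\aleph_1$ when both characteristics of Clause~(3) exceed $\aleph_2$.
We also make no claim that the lower bounds are optimal. At $\aleph_2$, the upper bound of Laver and Shelah \cite{LS} is a weakly compact cardinal.

Our construction does not seal antichains. We build $\lambda$ many trees at once, and prove that they cannot all fail to be Souslin.
The trees are defined by walks on ordinals \cite{Walks}, in the manner of K\"onig's coherent trees \cite{Konig},
and they are tied together by a form of the ascent paths used by Shelah and Stanley \cite{SS}.
In place of diamond we need only a small family of functions that meets any given few functions.
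This is a relative of Sierpi\'nski's onto mapping principle (see \cite{IR}), and we derive it from a square one cardinal lower.

\subsection*{Notation and conventions}
For a set of ordinals $C$, we let $\acc^+(C)$ be the set of nonzero $\alpha<\sup(C)$ with $\sup(C\cap\alpha)=\alpha$,
and we put $\acc(C):=C\cap\acc^+(C)$ and $\nacc(C):=C\setminus\acc(C)$. By convention, $\sup(\emptyset)=0$.
The set of ordinals below $\kappa$ of cofinality $\sigma$ is $E^\kappa_\sigma$, and $\sd$ denotes symmetric difference.
For an uncountable cardinal $\lambda$, we let $\lambda^-$ be the predecessor of $\lambda$ if there is one, and $\lambda$ itself otherwise.

The least size of a nonmeager set of reals is $\non(\mathcal M)$.
The least size of a family in ${}^{\omega_1}\omega_1$ that is unbounded modulo countable sets is $\mathfrak b_{\aleph_1}$.

\section{Square principles and meeting families}

\begin{defn} Let $\kappa$ be a regular uncountable cardinal. A sequence $\langle C_\alpha\mid\alpha<\kappa\rangle$ is \emph{coherent} iff:
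\begin{itemize}
\item $C_0=\emptyset$, $C_{\alpha+1}=\{\alpha\}$, and $C_\alpha$ is a club in $\alpha$ whenever $\alpha$ is a limit ordinal;
\item $C_\alpha\cap\bar\alpha=C_{\bar\alpha}$ whenever $\bar\alpha\in\acc(C_\alpha)$.
\end{itemize}
It witnesses $\square(\kappa)$ iff, in addition, no club $D\s\kappa$ satisfies $D\cap\alpha=C_\alpha$ for all $\alpha\in\acc(D)$.
For $\kappa=\lambda^+$, it witnesses $\square_\lambda$ iff, in addition to being coherent, it satisfies $\otp(C_\alpha)\le\lambda$ for all $\alpha$.
\end{defn}

Note that $\square_\lambda$ implies $\square(\lambda^+)$. The Corollary will rely on the following results.

\begin{fact}\label{inner} Let $\mu$ be a regular uncountable cardinal.
\begin{enumerate}
\item \textup{(\cite{Jensen})} If $\square_\mu$ fails, then $\mu^+$ is Mahlo in $\mathrm L$.
\item \textup{(\cite{Acta})} If $\square(\mu)$ fails, then $\mu$ is weakly compact in $\mathrm L$.
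\item \textup{(\cite{Schimmerling})} If $\mu\ge\aleph_2$, and $\square(\mu)$ and $\square_\mu$ both fail, then $0^\sharp$ exists.
\item \textup{(\cite{DJ})} If $0^\sharp$ does not exist, then every uncountable set of ordinals is covered by a constructible set of the same size,
and $\square_\lambda$ holds for every singular $\lambda$.
\end{enumerate}
\end{fact}

A \emph{$\kappa$-Souslin tree} is a tree of size $\kappa$ with neither chains nor antichains of size $\kappa$.
A downward closed $T\s{}^{<\kappa}2$ is \emph{uniformly coherent} iff each of its levels is a full equivalence class of the relation of equality modulo a finite set.

\begin{defn} Two functions \emph{meet} iff they agree at some point.
For infinite cardinals $\theta\le\lambda$, $\meet(\lambda,\theta)$ asserts the existence of a family $\mathcal G\s{}^\lambda\lambda$ of size at most $\lambda^+$
such that, for every $\mathcal H\s{}^\lambda\lambda$ of size at most $\theta$, some $g\in\mathcal G$ meets all members of $\mathcal H$.
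\end{defn}

\begin{remark}\label{range}
\begin{enumerate}
\item If $\lambda^\theta\le\lambda^+$, then $\meet(\lambda,\theta)$ holds, as witnessed by the functions that vanish outside of $\theta$.
\item The principle is unchanged if the domain is replaced by any set of size $\lambda$, and the range by any set $Y$ of size $\lambda^+$.
For the latter, write $Y$ as an increasing union of $\lambda^+$ many sets of size $\lambda$,
and note that one of them includes the ranges of any given $\theta$ many functions.
\end{enumerate}
\end{remark}

\begin{prop}\label{aleph1} If $\non(\mathcal M)\le\aleph_2$ or $\mathfrak b_{\aleph_1}=\aleph_2$, then $\meet(\aleph_1,\aleph_0)$ holds.
\end{prop}
\begin{proof} For each $\alpha<\omega_1$, fix a surjection $e_\alpha:\omega\rightarrow\alpha+1$.
It suffices to produce a family of partial functions. Below, $\langle h_r\mid r<\omega\rangle$ is an arbitrary sequence in ${}^{\omega_1}\omega_1$.

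$\br$ Suppose that $X\s{}^\omega\omega$ is nonmeager and $|X|\le\aleph_2$. Let $\mathcal G:=\{e_\alpha\circ x\mid \alpha<\omega_1,x\in X\}$.
If $\alpha$ bounds $\bigcup_{r<\omega}h_r[\omega]$, then, for each $r$, the set of $x\in{}^\omega\omega$ for which $e_\alpha\circ x$ meets $h_r$ is open and dense.
Some $x\in X$ belongs to all of these sets.

$\br$ Suppose that $\mathcal F\s{}^{\omega_1}\omega_1$ is an unbounded family of size $\aleph_2$.
By Moore \cite{Moore}, there is $d:[\omega_1]^2\rightarrow\omega$ such that, for all uncountable $A,B\s\omega_1$ and $n<\omega$,
there are $\nu\in A$ and $\pi\in B$ with $\nu<\pi$ and $d(\nu,\pi)=n$.
Let $\mathcal G$ consist of the functions
$$g_{f,\pi}(\nu):=e_{f(\nu)}(d(\nu,\pi))\quad(\nu<\pi),$$
for $f\in\mathcal F$ and $\pi<\omega_1$.
Pick $f\in\mathcal F$ such that $\sup_{r<\omega}h_r(\nu)\le f(\nu)$ for uncountably many $\nu$.
For each $r$, there is $n_r$ for which $A_r:=\{\nu<\omega_1\mid e_{f(\nu)}(n_r)=h_r(\nu)\}$ is uncountable.
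For all but countably many $\pi$, some $\nu\in A_r\cap\pi$ satisfies $d(\nu,\pi)=n_r$.
So, for a large enough $\pi$, $g_{f,\pi}$ meets every $h_r$.
\end{proof}

\section{Meeting families from square}

We start with two standard consequences of $\square(\lambda)$. For stronger versions, see \cite[Lemma~2.2]{Rinot19} and \cite{Rinot14}, respectively.

\begin{lemma}\label{gaps} Suppose that $\langle D_\alpha\mid\alpha<\lambda\rangle$ witnesses $\square(\lambda)$.
\begin{enumerate}
\item For every club $E\s\lambda$ and every stationary $S\s\acc(\lambda)$, there are cofinally many $\mu\in S$ with $\sup((E\cap\mu)\setminus D_\mu)=\mu$.
\item There is $\epsilon<\lambda$ such that, for cofinally many $\gamma<\lambda$, the set $\{\mu\in\acc(\lambda)\mid \min(D_\mu\setminus\epsilon)=\gamma\}$ is stationary.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Otherwise, Fodor's lemma gives $\epsilon<\lambda$ such that $(E\cap\mu)\setminus\epsilon\s D_\mu$ for cofinally many $\mu$.
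Any two ordinals $\gamma<\gamma'$ from $B:=\acc(E\setminus\epsilon)$ then belong to $\acc(D_\mu)$ for a common $\mu$, so that $D_\gamma=D_{\gamma'}\cap\gamma$.
The club $\bigcup_{\gamma\in B}D_\gamma$ contradicts $\square(\lambda)$.

(2) Otherwise, Fodor's lemma gives, for every $\epsilon$, an ordinal $f(\epsilon)<\lambda$ and a club $E_\epsilon$
such that $\min(D_\mu\setminus\epsilon)<f(\epsilon)$ for all $\mu\in E_\epsilon$.
Let $E$ be the club of those limit ordinals in the diagonal intersection of the sets $E_\epsilon$ that are closed under $f$.
Then $E\cap\mu\s D_\mu$ for all $\mu\in E$, contradicting Clause~(1).
\end{proof}

\begin{thm}\label{onto} Suppose that $\lambda=\theta^+$ for an uncountable cardinal $\theta$, and that $\square(\lambda)$ holds.
Then $\meet(\lambda,\theta)$ holds, and is witnessed by a family of size $\lambda$.
\end{thm}
\begin{proof} Let $\langle D_\alpha\mid\alpha<\lambda\rangle$ witness $\square(\lambda)$, and let $\epsilon$ be given by Lemma~\ref{gaps}(2).
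We may then fix $\psi:\lambda\rightarrow\theta$ such that $\psi(\beta)$ depends only on $\min(D_\beta\setminus\epsilon)$ whenever the latter exists,
and such that $S_t:=\{\mu\in\acc(\lambda)\mid\psi(\mu)=t\}$ is stationary for all $t<\theta$.
For each $\alpha<\lambda$, fix a surjection $e_\alpha:\theta\rightarrow\alpha+1$.

For $\nu\le\delta<\lambda$, the \emph{walk} from $\delta$ to $\nu$ is the sequence $\delta=\delta_0>\dots>\delta_k=\nu$ given by $\delta_{n+1}:=\min(D_{\delta_n}\setminus\nu)$.
We say that it has $k$ steps, and for $m\le k$ we write $\tr_m(\nu,\delta):=\delta_{k-m}$.
We consider two kinds of \emph{rules} for extracting an ordinal from this walk:
\begin{itemize}
\item For $m<\omega$ and $t<\theta$, the rule $\langle m;t\rangle$ is defined at $(\nu,\delta)$ iff $m<k$. Its value is $e_{\tr_m(\nu,\delta)}(t)$.
\item For $m<n<\omega$, the rule $[m,n]$ is defined at $(\nu,\delta)$ iff $n\le k$. Its value is $e_{\tr_m(\nu,\delta)}(\psi(\tr_n(\nu,\delta)))$.
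\end{itemize}

\begin{claim}\label{persist} Suppose that $\epsilon<\mu\le\delta<\lambda$, and that $\mu$ is a limit ordinal.
Then, for all large enough $\nu<\mu$, every rule defined at $(\nu,\mu)$ is defined at $(\nu,\delta)$, and has the same value there.
\end{claim}
\begin{proof} Let $\beta$ be the first ordinal on the walk from $\delta$ to $\mu$ for which $\beta=\mu$ or $\mu\in\acc(D_\beta)$.
Then $D_\beta\cap\mu=D_\mu$, and hence $\psi(\beta)=\psi(\mu)$.
For each ordinal $\beta'$ that precedes $\beta$ on this walk, $\sup(D_{\beta'}\cap\mu)<\mu$.
If $\nu<\mu$ is above these finitely many suprema, then the walk from $\delta$ to $\nu$ passes through $\beta$.
From there on it coincides with the walk from $\mu$ to $\nu$, except that $\beta$ stands in place of $\mu$.
A rule defined at $(\nu,\mu)$ refers to the top of that walk only through $\psi$.
\end{proof}

Let $h\in{}^\lambda\lambda$. Say that a set $R$ of rules \emph{catches $h$ at} a limit ordinal $\mu>\epsilon$ iff,
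for cofinally many $\nu<\mu$, some rule in $R$ has the value $h(\nu)$ at $(\nu,\mu)$.
Say that $R$ \emph{catches} $h$ iff it does so at cofinally many $\mu<\lambda$.

\begin{claim}\label{single} If $R$ catches $h$ and $|R|<\theta$, then a single rule from $R$ catches $h$.
\end{claim}
\begin{proof} Put $\sigma:=(|R|+\aleph_0)^+$, so that $\sigma\le\theta$.
There are cofinally many $\delta\in E^\lambda_\sigma$ that are limits of ordinals at which $R$ catches $h$.
By Claim~\ref{persist}, $R$ catches $h$ at each such $\delta$. As $\cf(\delta)>|R|$, a single rule does so.
The same rule works for cofinally many $\delta$.
\end{proof}

\begin{claim}\label{rule} Every $h\in{}^\lambda\lambda$ is caught by a rule of the form $[m,n]$.
\end{claim}
\begin{proof} Let $E$ be the club of limit ordinals closed under $h$, and pick $\sigma\in\{\omega,\omega_1\}$ distinct from $\cf(\theta)$.
By Lemma~\ref{gaps}(1), there are cofinally many $\mu\in E^\lambda_\sigma$ with $\sup((E\cap\mu)\setminus D_\mu)=\mu$.
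For such $\mu$, let $\gamma\in(E\cap\mu)\setminus D_\mu$, and let $\sup(D_\mu\cap\gamma)<\nu<\gamma$.
The first step of the walk from $\mu$ to $\nu$ leads to $\alpha:=\min(D_\mu\setminus\gamma)$, and $h(\nu)<\gamma<\alpha$.
So some rule $\langle m;t\rangle$ has the value $h(\nu)$ at $(\nu,\mu)$.
As $\cf(\mu)\neq\cf(\theta)$, there is $i<\theta$ such that $\{\langle m;t\rangle\mid m<\omega,t<i\}$ catches $h$ at $\mu$.
The same $i$ works for cofinally many $\mu$. By Claim~\ref{single}, we may thus fix a single rule $\langle m;t\rangle$ that catches $h$.
Let $G$ be the set of ordinals at which it does so.

By Lemma~\ref{gaps}(1), there are cofinally many $\mu\in S_t$ with $\sup((\acc^+(G)\cap\mu)\setminus D_\mu)=\mu$.
For such $\mu$, let $\gamma\in(\acc^+(G)\cap\mu)\setminus D_\mu$, and put $\eta:=\sup(D_\mu\cap\gamma)$ and $\alpha:=\min(D_\mu\setminus\gamma)$.
Pick $\delta\in G$ with $\eta<\delta<\gamma$.
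By Claim~\ref{persist}, there is $\nu\in(\eta,\delta)$ such that $\langle m;t\rangle$ has the value $h(\nu)$ at $(\nu,\alpha)$.
The walk from $\mu$ to $\nu$ first steps to $\alpha$.
If it has $n$ steps in total, then, since $\psi(\mu)=t$, the rule $[m,n]$ has the value $h(\nu)$ at $(\nu,\mu)$.
So the countable set of all rules of the second kind catches $h$, and we appeal to Claim~\ref{single} once more.
\end{proof}

Let $\langle r_k\mid k<\omega\rangle$ list the rules of the second kind.
As $\lambda\ge\aleph_2$, Shelah's club guessing theorem \cite[Chapter~III, \S2]{CA} provides, for each $\delta\in E^\lambda_\omega$,
an increasing sequence $\langle\alpha^\delta_k\mid k<\omega\rangle$ converging to $\delta$, in such a way that every club in $\lambda$ includes one of these sequences.
Define $g_\delta\in{}^\lambda\lambda$ by letting $g_\delta(\nu)$ be the value of $r_k$ at $(\nu,\delta)$,
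whenever $\alpha^\delta_k\le\nu<\alpha^\delta_{k+1}$ and this value is defined, and $0$ otherwise.

Let $\mathcal H\s{}^\lambda\lambda$ have size at most $\theta$. For $h\in\mathcal H$, use Claim~\ref{rule} to find $k(h)$
such that $r_{k(h)}$ catches $h$ at all points of some cofinal $G_h\s\lambda$.
Pick $\delta$ such that $\alpha^\delta_k\in\bigcap_{h\in\mathcal H}\acc^+(G_h)$ for all $k$.
For each $h\in\mathcal H$, some $\mu\in G_h$ lies strictly between $\alpha^\delta_{k(h)}$ and $\alpha^\delta_{k(h)+1}$.
By Claim~\ref{persist}, $g_\delta$ agrees with $h$ cofinally often below $\mu$.
\end{proof}

\begin{cor}\label{singular} If $\lambda$ is as in Clause~\textup{(1)} of the Main Theorem, then $\meet(\lambda,\lambda)$ holds.
\end{cor}
\begin{proof} Put $\sigma:=\cf(\lambda)+\aleph_1$.
Fix an increasing sequence $\langle\theta_i\mid i<\cf(\lambda)\rangle$ of cardinals above $\sigma$, converging to $\lambda$, such that $\square(\theta_i^+)$ holds for all $i$.

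Let $i<\cf(\lambda)$. Let $\mathcal F_i$ be the family given by Theorem~\ref{onto} for $\theta_i^+$.
Fix a cofinal $\mathcal K_i\s[\lambda]^{\le\theta_i^+}$ of size at most $\lambda^+$, consisting of nonempty sets,
and a surjection $p_K:\theta_i^+\rightarrow K$ for each $K\in\mathcal K_i$.
Given $\theta_i$ many functions in ${}^\lambda\lambda$, their restrictions to $\theta_i^+$ all factor through a single $p_K$.
So the functions $p_K\circ f$, for $K\in\mathcal K_i$ and $f\in\mathcal F_i$, extended to $\lambda$ arbitrarily, form a witness $\mathcal G_i$ to $\meet(\lambda,\theta_i)$.

Put $\mathcal G:=\bigcup_{i<\cf(\lambda)}\mathcal G_i$. Since $\cf([\lambda]^{\le\sigma},{\s})\le\lambda^+$, also $\cf([\lambda^+]^{\le\sigma},{\s})\le\lambda^+$.
So we may fix a cofinal $\mathcal A\s[\mathcal G]^{\le\sigma}$ of size at most $\lambda^+$, consisting of nonempty sets.
For $A\in\mathcal A$, fix a listing $\langle g^A_a\mid a<\sigma\rangle$ of $A$,
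and define $g^A:\sigma\times\lambda\rightarrow\lambda$ by $g^A(a,\nu):=g^A_a(\nu)$.

Let $\langle h_r\mid r<\lambda\rangle$ be any functions from $\sigma\times\lambda$ to $\lambda$.
For each $i$, pick $g_i\in\mathcal G_i$ that meets $h_r(a,\cdot)$ for all $r<\theta_i$ and $a<\sigma$.
Pick $A\in\mathcal A$ containing all the functions $g_i$. Then $g^A$ meets every $h_r$.
\end{proof}

\section{Proof of the Main Theorem}

We shall need Todor\v{c}evi\'c's function $\rho$.
Given a witness $\langle C_\beta\mid\beta<\lambda^+\rangle$ to $\square_\lambda$, and $\gamma<\beta<\lambda^+$,
let $\Lambda(\gamma,\beta)$ be the largest element of $\acc(C_\beta)\cap(\gamma+1)$, or $0$ if there is none.
The set $C_\beta\cap[\Lambda(\gamma,\beta),\gamma)$ is finite. Put $\rho(\gamma,\gamma):=0$, and
$$\rho(\gamma,\beta):=\max\{\otp(C_\beta\cap\gamma),\ \rho(\gamma,\min(C_\beta\setminus\gamma)),\ \rho(\zeta,\gamma)\mid \zeta\in C_\beta\cap[\Lambda(\gamma,\beta),\gamma)\}.$$
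This is an ordinal below $\lambda$. For $k<\lambda$, write $F_k(\beta):=\{\gamma\le\beta\mid\rho(\gamma,\beta)\le k\}$.

\begin{fact}[{\cite[\S7.3]{Walks}}]\label{rho} For all $k<\lambda$ and $\alpha\le\gamma\le\beta<\lambda^+$:
\begin{enumerate}
\item $|F_k(\beta)|\le|k|+\aleph_0$;
\item $\rho(\alpha,\beta)\le\max\{\rho(\alpha,\gamma),\rho(\gamma,\beta)\}$ and $\rho(\alpha,\gamma)\le\max\{\rho(\alpha,\beta),\rho(\gamma,\beta)\}$.
\end{enumerate}
In particular, if $\gamma\in F_k(\beta)$, then $F_k(\gamma)=F_k(\beta)\cap(\gamma+1)$.
\end{fact}

All three clauses of the Main Theorem will follow from the next result.

\begin{thm}\label{main} Suppose that $\lambda$ is an uncountable cardinal, and that $\square_\lambda$ and $\meet(\lambda,\lambda^-)$ both hold.
Then there exists a uniformly coherent $\lambda^+$-Souslin tree.
\end{thm}
\begin{proof} Put $\kappa:=\lambda^+$ and $\theta:=\lambda^-$, and let $\langle C_\beta\mid\beta<\kappa\rangle$ witness $\square_\lambda$.
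By Remark~\ref{range}(2), fix a sequence $\langle g_\xi\mid\xi<\kappa\rangle$ of functions from $\lambda$ to $[\kappa]^{<\omega}$
such that, for any $\theta$ many such functions, there are cofinally many $\xi$ for which $g_\xi$ meets all of them.

Call the elements of $\lambda\times\lambda$ \emph{labels}. We attach to each label $\tau$ a set $b_\tau\s\theta$, as follows:

$\br$ If $\lambda$ is a successor cardinal, let the sets $b_\tau$ be distinct members of an independent family of subsets of $\theta$.

$\br$ If $\lambda$ is a limit cardinal, let them enumerate the singletons of $\theta$ without repetition.

Put $\chi:=\cf(\lambda)^+$ if $\lambda$ is singular, and $\chi:=\aleph_0$ otherwise. For a set $\Sigma$ of labels, write $b(\Sigma):=\bigcup_{\tau\in\Sigma}b_\tau$.
In all cases,
\begin{equation}\label{indep}
\text{if }|\Sigma|<\chi\text{ and }\tau\notin\Sigma,\text{ then }b_\tau\nsubseteq b(\Sigma).
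\end{equation}
Call $Z\s\theta$ \emph{null} iff $Z\s b(\Sigma)$ for a finite $\Sigma$, and \emph{small} iff $Z\s b(\Sigma)$ for some $\Sigma$ of size less than $\chi$. Then
\begin{equation}\label{union}
\text{the union of a $\s$-increasing $\cf(\lambda)$-sequence of null sets is small.}
\end{equation}
For a singular $\lambda$, this is immediate. For a regular $\lambda$, the sequence is eventually constant, because either $\theta<\lambda$ or the null sets are finite.

For $\alpha<\kappa$ and $k<\lambda$, define the label $\tau(\alpha,k):=(k,\otp(F_k(\alpha)))$. By Fact~\ref{rho},
\begin{equation}\label{inj}
\text{if }\alpha,\alpha'\in F_\ell(\beta)\text{ and }\tau(\alpha',k)=\tau(\alpha,\ell),\text{ then }(\alpha',k)=(\alpha,\ell).
\end{equation}
Also fix a surjection $\pi_{\alpha,k}:\theta\rightarrow F_k(\alpha)$.

Our trees are indexed by $I:=\theta\times\theta\times\lambda$. For $v=(y,q,\nu)\in I$, we call $y$ the \emph{block} of $v$, and define a finite set
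$$m^v_{\alpha,k}:=\begin{cases}g_{\pi_{\alpha,k}(q)}(\nu)&\text{if }y\in b_{\tau(\alpha,k)};\\ \emptyset&\text{otherwise.}\end{cases}$$
By recursion on $\beta<\kappa$, define $c^v_\beta\s\beta$ via
$$c^v_\beta:=\bigcup_{\alpha\in\nacc(C_\beta)}\left(c^v_\alpha\sd m^v_{\alpha,\rho(\alpha,\beta)}\right)\cap[\sup(C_\beta\cap\alpha),\alpha).$$
If $\gamma\in\acc(C_\beta)$, then $C_\beta\cap\gamma=C_\gamma$, so that $\rho(\alpha,\beta)=\rho(\alpha,\gamma)$ for all $\alpha<\gamma$.
In this case, then, $c^v_\beta\cap\gamma=c^v_\gamma$.

\begin{claim}\label{diff} Suppose that $\gamma\in F_\ell(\beta)$. Then there is a finite $P\s F_\ell(\beta)\times(\ell+1)$ such that, for all $v\in I$,
$$(c^v_\beta\cap\gamma)\sd c^v_\gamma\s\bigcup_{(\alpha,k)\in P}m^v_{\alpha,k}.$$
\end{claim}
\begin{proof} We argue by induction on $\beta$. If $\gamma=\beta$ or $\gamma\in\acc(C_\beta)$, take $P:=\emptyset$.
Otherwise, put $\Lambda:=\Lambda(\gamma,\beta)$, $Y:=C_\beta\cap[\Lambda,\gamma)$ and $\alpha^*:=\min(C_\beta\setminus\gamma)$, noting that $\alpha^*\in\nacc(C_\beta)$.
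By the definition of $\rho$, we have $Y\s F_\ell(\gamma)\s F_\ell(\beta)$ and $\gamma\in F_\ell(\alpha^*)$. So $Y\s F_\ell(\alpha^*)$, and hence
$$\rho(\alpha^*,\beta)=\max\{\otp(C_\beta\cap\gamma),\ \rho(\zeta,\alpha^*)\mid\zeta\in Y\}\le\ell.$$
If $\Lambda>0$, then $\Lambda\in Y$, and $c^v_\beta$ agrees with $c^v_\Lambda$ below $\Lambda$.
Every other point below $\gamma$ lies in $[\sup(C_\beta\cap\alpha),\alpha)$ for some $\alpha\in(Y\cup\{\alpha^*\})\cap\nacc(C_\beta)$,
and on this interval $c^v_\beta$ agrees with $c^v_\alpha\sd m^v_{\alpha,\rho(\alpha,\beta)}$.
So let $P$ consist of these finitely many pairs $(\alpha,\rho(\alpha,\beta))$,
together with the sets that the induction hypothesis provides for $\gamma\in F_\ell(\alpha^*)$ and for each $\zeta\in Y\s F_\ell(\gamma)$.
This is as sought, since $F_\ell(\alpha^*)$ and $F_\ell(\gamma)$ are included in $F_\ell(\beta)$.
\end{proof}

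Thus, for all $\gamma\le\beta$, the set $(c^v_\beta\cap\gamma)\sd c^v_\gamma$ is finite,
and there is a null set $N(\gamma,\beta)$ such that $c^v_\beta\cap\gamma=c^v_\gamma$ whenever the block of $v$ is not in $N(\gamma,\beta)$.
The next claim singles out one term of the difference.

\begin{claim}\label{walk} Suppose that $\mu<\beta<\kappa$, $\mu$ is a limit ordinal, and $\otp(C_\mu)\le i<\otp(C_\beta\cap\mu)$.
Then there are $\ell>i$, $\alpha\in F_\ell(\beta)\cap[\mu,\beta)$, $\eta<\mu$ and a finite set $\Sigma$ of labels such that:
\begin{enumerate}
\item $\mu\in F_\ell(\alpha)$ and $\tau(\alpha,\ell)\notin\Sigma$;
\item for every $v\in I$ whose block is not in $b(\Sigma)$, if $m^v_{\alpha,\ell}\s[\eta,\mu)$, then $c^v_\beta\cap\mu=c^v_\mu\sd m^v_{\alpha,\ell}$.
\end{enumerate}
\end{claim}
\begin{proof} Let $\beta=\beta_0>\dots>\beta_n=\mu$ be given by $\beta_{t+1}:=\min(C_{\beta_t}\setminus\mu)$.
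Put $k_t:=\rho(\beta_{t+1},\beta_t)$ and $\ell:=\max_{t<n}k_t$. Then $\ell\ge k_0\ge\otp(C_\beta\cap\mu)>i$,
and by Fact~\ref{rho}, $\beta_{t'}\in F_\ell(\beta_t)$ whenever $t\le t'\le n$.

Let $J:=\{t<n\mid\beta_{t+1}\in\nacc(C_{\beta_t})\}$.
If $t<n$ is not in $J$, then $\beta_{t+1}=\mu\in\acc(C_{\beta_t})$, so that $c^v_{\beta_t}\cap\mu=c^v_\mu$ for all $v$, and $k_t=\otp(C_\mu)<\ell$.
We may therefore pick $t^*\in J$ with $k_{t^*}=\ell$. Put $\alpha:=\beta_{t^*+1}$ and $\eta:=\max_{t\in J}\sup(C_{\beta_t}\cap\mu)$, so that $\eta<\mu$.
By the recursive definition, on the interval $[\eta,\mu)$,
the set $c^v_\beta$ agrees with the symmetric difference of $c^v_\mu$ and the sets $m^v_{\beta_{t+1},k_t}$ for $t\in J$.
The pair $(\alpha,\ell)$ occurs here exactly once.

Let $P$ be given by Claim~\ref{diff} for $\mu\in F_\ell(\beta)$.
Let $\Sigma$ be the set of labels of all pairs in $P\cup\{(\beta_{t+1},k_t)\mid t\in J\}$ other than $(\alpha,\ell)$.
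By \eqref{inj}, $\tau(\alpha,\ell)\notin\Sigma$.
Let $v$ be as in Clause~(2). Then $m^v_{\alpha',k}=\emptyset$ for each of these other pairs $(\alpha',k)$.
So, on $[\eta,\mu)$, the set $c^v_\beta$ agrees with $c^v_\mu\sd m^v_{\alpha,\ell}$,
and, by the choice of $P$, it agrees with $c^v_\mu$ below $\eta$.
\end{proof}

For $\beta<\kappa$ and a set $x$, let $[x]_\beta\in{}^\beta2$ be the characteristic function of $x\cap\beta$. For $v\in I$, put
$$T_v:=\{[c^v_\beta\sd x]_\beta\mid\beta<\kappa,\ x\in[\kappa]^{<\omega}\}.$$
By Claim~\ref{diff}, $T_v$ is a uniformly coherent tree of height $\kappa$.
Its levels have size at most $\lambda$, and each node has extensions in all higher levels.
A cofinal branch would give rise to an antichain of size $\kappa$, by flipping the last value of each of its nodes of successor height.
So it suffices to show that some $T_v$ has no antichain of size $\kappa$.

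Towards a contradiction, fix an antichain $A_v\s T_v$ of size $\kappa$ for every $v\in I$.
Let $U_v$ be the set of nodes of $T_v$ having $\kappa$ many extensions in $A_v$.
Then $U_v$ is downward closed, it meets every level, and every node of $T_v$ has an extension outside of $U_v$.
Say that a pair $(v,x)\in I\times[\kappa]^{<\omega}$ is \emph{alive at} $\beta$ iff $[c^v_\beta\sd x]_\beta\in U_v$. Its block is the block of $v$.
Note that if $\gamma\le\beta$, then a pair that is alive at $\beta$ is also alive at $\gamma$, unless its block is in $N(\gamma,\beta)$.

\begin{claim}\label{stable} There are $\beta^*<\kappa$ and finite sets $x_v\s\beta^*$, for $v\in I$, such that, for every $\beta\ge\beta^*$, the following set is small:
$$Z(\beta):=\{y<\theta\mid\text{for some }v\text{ with block }y,\ (v,x_v)\text{ is not alive at }\beta\}.$$
\end{claim}
\begin{proof} Write $I$ as an increasing union of sets $I_j$, for $j<\cf(\lambda)$, each of size less than $\lambda$.
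Let $j<\cf(\lambda)$, and put $\sigma:=(|I_j|+\aleph_0)^+$.
For $\beta\in E^\kappa_\sigma$, choose for each $v\in I_j$ a finite $x\s\beta$ such that $(v,x)$ is alive at $\beta$.
The union of the chosen sets is bounded in $\beta$. By Fodor's lemma, a single $\epsilon_j<\kappa$ bounds it for cofinally many $\beta$.
Put $\epsilon:=\sup_{j<\cf(\lambda)}\epsilon_j$. Given $\gamma<\kappa$, we pass to such a $\beta\ge\gamma$ for each $j$, and infer from \eqref{union} that:
\begin{itemize}
\item[$(*)$] the blocks of those $v\in I$ for which no pair $(v,x)$ with $x\s\epsilon$ is alive at $\gamma$ form a small set.
\end{itemize}

Next, write $I\times[\epsilon]^{<\omega}$ as an increasing union of sets $W_j$, for $j<\cf(\lambda)$, each of size less than $\lambda$.
We show that for each $j$ there is $\delta_j<\kappa$ such that, for all $\beta\ge\delta_j$,
the blocks of the pairs in $W_j$ that are alive at $\delta_j$ but not at $\beta$ form a null set.
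If not, then, for $\sigma:=(|W_j|+\aleph_0)^+$, we may construct an increasing sequence $\langle\gamma_a\mid a<\sigma\rangle$ such that, for each $a$,
the blocks of the pairs in $W_j$ that are alive at $\gamma_a$ but not at $\gamma_{a+1}$ form a nonnull set.
Let $\beta<\kappa$ bound this sequence. For each $a$, choose such a pair whose block is not in $N(\gamma_a,\beta)\cup N(\gamma_{a+1},\beta)$.
The same pair $(v,x)$ is chosen for some $a<a'$.
Then the restriction of $[c^v_\beta\sd x]_\beta$ to $\gamma_{a'}$ is in $U_v$, and its restriction to $\gamma_{a+1}\le\gamma_{a'}$ is not.
This is impossible, as $U_v$ is downward closed.

Fix $\beta^*<\kappa$ above $\epsilon$ and all the ordinals $\delta_j$.
For $v\in I$, choose a finite $x_v\s\epsilon$, in such a way that $(v,x_v)$ is alive at $\beta^*$ whenever this is possible.
Let $\beta\ge\beta^*$. A pair that is alive at $\beta^*$ is alive at $\delta_j$, unless its block is in $N(\delta_j,\beta^*)$.
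So, for each $j$, the blocks of the pairs in $W_j$ that are alive at $\beta^*$ but not at $\beta$ form a null set.
By \eqref{union} and $(*)$, it follows that $Z(\beta)$ is small.
\end{proof}

Fix $\beta^*$ and $\langle x_v\mid v\in I\rangle$ as in the claim.
Call a triple $(\gamma,\gamma',\xi)$ \emph{good} iff $\beta^*\le\gamma<\gamma'<\xi<\kappa$ and, for all $y,q<\theta$, there is $\nu<\lambda$ such that, for $v:=(y,q,\nu)$,
$$g_\xi(\nu)\s[\gamma,\gamma')\quad\text{and}\quad[c^v_{\gamma'}\sd x_v\sd g_\xi(\nu)]_{\gamma'}\notin U_v.$$

\begin{claim}\label{good} There are $i<\lambda$ and a cofinal $X\s\acc(\kappa)$ such that, for all $\mu\in X$,
we have $\otp(C_\mu)\le i$, and for cofinally many $\gamma<\mu$ there is a good triple $(\gamma,\gamma',\xi)$ with $\gamma',\xi\in F_i(\mu)\cap\mu$.
\end{claim}
\begin{proof} We first show that every $\gamma\ge\beta^*$ begins a good triple.
Altogether, the trees have $\lambda$ many nodes of height $\gamma$.
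So there is $\gamma'>\gamma$ such that, for all $v$, every node of $T_v$ of height $\gamma$ has an extension of height $\gamma'$ outside of $U_v$.
Apply this to the node $[c^v_{\gamma'}\sd x_v]_\gamma$, to obtain a finite $w_v\s[\gamma,\gamma')$ with $[c^v_{\gamma'}\sd x_v\sd w_v]_{\gamma'}\notin U_v$.
Now, pick $\xi>\gamma'$ such that $g_\xi$ meets the function $\nu\mapsto w_{(y,q,\nu)}$ for all $y,q<\theta$.

Pick $\sigma\in\{\omega,\omega_1\}$ distinct from $\cf(\lambda)$.
There are cofinally many $\mu<\kappa$ that are suprema of a sequence of $\sigma$ many good triples, each lying entirely above its predecessors.
For each such $\mu$, since $\cf(\mu)\neq\cf(\lambda)$, we have $\otp(C_\mu)<\lambda$,
and a single $i<\lambda$ bounds $\otp(C_\mu)$, $\rho(\gamma',\mu)$ and $\rho(\xi,\mu)$ for cofinally many of these triples.
The same $i$ works for cofinally many $\mu$.
\end{proof}

Fix such $i$ and $X$. Pick $\beta\in\acc^+(X)$ above $\beta^*$ with $\cf(\beta)>i$ and $\cf(\beta)\ge\chi$.
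Fix a set $\Sigma_0$ of fewer than $\chi$ labels such that $Z(\beta)\s b(\Sigma_0)$.
By \eqref{inj}, there are fewer than $\chi$ pairs $(\alpha,\ell)$ with $\alpha\in F_\ell(\beta)\cap\beta$ and $\tau(\alpha,\ell)\in\Sigma_0$.
So we may pick $\mu\in X\cap\beta$ that is above the first coordinates of all of these pairs, and is large enough that $\otp(C_\beta\cap\mu)>i$.
Let $\ell,\alpha,\eta,\Sigma$ be given by Claim~\ref{walk}. As $\alpha\ge\mu$, we have $\tau(\alpha,\ell)\notin\Sigma_0$.

Fix a good triple $(\gamma,\gamma',\xi)$ with $\gamma>\eta$ and $\gamma',\xi\in F_i(\mu)\cap\mu$.
Let $\Sigma_1$ be the set of labels of the pairs that Claim~\ref{diff} provides for $\gamma'\in F_i(\mu)$.
As $\ell>i$, we have $\tau(\alpha,\ell)\notin\Sigma_1$. By \eqref{indep}, we may thus pick
$$y\in b_{\tau(\alpha,\ell)}\setminus b(\Sigma\cup\Sigma_0\cup\Sigma_1).$$
Since $\xi\in F_i(\mu)\s F_\ell(\alpha)$, there is $q<\theta$ with $\pi_{\alpha,\ell}(q)=\xi$.
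Let $\nu$ be given by the goodness of the triple for $y$ and $q$, and put $v:=(y,q,\nu)$.
Then $m^v_{\alpha,\ell}=g_\xi(\nu)\s[\gamma,\gamma')\s[\eta,\mu)$. As $y\notin b(\Sigma)\cup b(\Sigma_1)$, it follows that
$$c^v_\beta\cap\gamma'=(c^v_\mu\cap\gamma')\sd g_\xi(\nu)=c^v_{\gamma'}\sd g_\xi(\nu).$$
So the restriction of $[c^v_\beta\sd x_v]_\beta$ to $\gamma'$ is not in $U_v$, and $(v,x_v)$ is not alive at $\beta$.
That is, $y\in Z(\beta)\s b(\Sigma_0)$, contradicting the choice of $y$.
\end{proof}

\begin{remark} By Remark~\ref{range}(1), for $\lambda=\theta^+$, Theorem~\ref{main} applies whenever $2^\theta\le\theta^{++}$.
The Souslin trees of \cite{LHR} are obtained from $2^\theta=\theta^+$, but they are moreover $\lambda$-complete.
\end{remark}

\begin{proof}[Proof of the Main Theorem] In Clauses (1), (2) and (3), $\meet(\lambda,\lambda^-)$ holds
by Corollary~\ref{singular}, Theorem~\ref{onto} and Proposition~\ref{aleph1}, respectively. Now, apply Theorem~\ref{main}.
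\end{proof}

\begin{proof}[Proof of the Corollary] (1) Suppose that $\lambda$ is singular, and that $0^\sharp$ does not exist.
By Fact~\ref{inner}(4), $\square_\lambda$ holds. As $\lambda$ has at most $\lambda^+$ constructible subsets,
the same fact gives $\cf([\lambda]^{\le\theta},{\s})\le\lambda^+$ for every uncountable $\theta<\lambda$.
By Fact~\ref{inner}(3), for every successor cardinal $\mu\in[\aleph_2,\lambda)$, at least one of $\square(\mu)$ and $\square(\mu^+)$ holds.
So Clause~(1) of the Main Theorem applies.

Clauses (2) and (3) follow from the corresponding clauses of the Main Theorem, by Fact~\ref{inner}(1) and (2).
Finally, suppose that $\mathrm L$ has no inaccessible cardinals. Then $0^\sharp$ does not exist and there are no weakly inaccessible cardinals.
So every regular $\kappa\ge\aleph_3$ is the successor of a cardinal $\lambda$ to which Clause~(1) or Clause~(2) applies.
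\end{proof}

\end{document}
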